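\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Def}{Definition}[section]

\newcommand{\RR}{{\bf R}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\qed}{\hspace*{\fill}Q.E.D.}
\newcommand{\pf}[1]{\bigskip\noindent{\bf #1:}}
\newcommand{\step}[1]{\medskip\noindent{\em #1.}}

\title{\bf The Manifold Structure of \\ a Ricci Limit of Manifolds \\ with Bounded Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
{Abstract}
\end{center}
Hupp, Naber and Wang asked whether a limit of $n$-manifolds with Ricci
curvature bounded below and uniformly bounded homology is a topological
manifold on an open dense set. We show that the answer is yes exactly when
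$n\le 4$. In dimension four it suffices to bound the second homology. In
dimension five there is a counterexample in which every manifold is the
sphere. We also obtain a circle fibration theorem, with finitely many
exceptional points, for four-manifolds collapsing to $\RR^3$.

\section{Introduction}

We determine the dimensions in which a bound on homology forces a collapsed
Ricci limit space to be a manifold on an open dense set. It does so for
limits of four-manifolds (Thm~\ref{ThmA}), and it fails to do so for limits
of five-spheres (Thm~\ref{ThmB}). This answers a question of Hupp, Naber and
Wang for every dimension of the approximating manifolds (Cor~\ref{Cor1}). The
four dimensional argument also yields a fibration theorem (Cor~\ref{Cor2}).

Let $X$ be a pointed Gromov-Hausdorff limit of complete manifolds $M_i^n$
with a uniform lower bound on Ricci curvature. By work of Cheeger and Colding
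[ChCo2] and of Colding and Naber [CoNa1], there is an integer $k\le n$, the
{\em essential dimension}, such that at almost every point of $X$ all tangent
cones are $\RR^k$. These points are called {\em regular}, and they are dense.
In 1997, Cheeger and Colding showed that when $k=n$ each regular point has a
Euclidean neighborhood [ChCo2]. When $k=1$ the whole space is a manifold,
possibly with boundary [Ho], [KiLa], and Bru\`e and Deng have recently proven
the same for $k=2$ [BrDe].

For larger $k$ there may be no manifold points at all. Hupp, Naber and Wang
found such a limit with $(n,k)=(6,4)$ [HuNaWa], and Zhou found one with $k=3$
[Zh1]. The topology of $M_i$ is unbounded in both constructions. This led to
the following question [HuNaWa, Question 1.1]:

\begin{quote}
If the number of generators of $H_*(M_i,\ZZ)$ is bounded, is $X$ a
topological manifold on an open dense subset?
\end{quote}

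\noindent
In November 2026, Zhou gave counterexamples with $n=k+2\geq 8$ [Zh2]. That
left the dimensions $4\le n\le 7$.

We treat $n=4$ with the method by which Shen and Sormani computed the
codimension one homology of an open manifold of nonnegative Ricci curvature
[ShSo]. In their argument the splitting theorem, applied on a covering space,
allows loops to be moved, and Poincar\'e duality converts this information
about loops into information about higher homology. Here loops are moved
around a thin spherical shell rather than out to infinity, and duality
produces two-cycles with a nonzero intersection number.

\begin{Thm} \label{ThmA}
Let $M_i^4$ be complete manifolds with $\Ric\ge -3$ and
$$
\sup_i\ \dim H_2(M_i,\ZZ_2)<\infty .
$$
Suppose $(M_i,p_i)$ converges to a space $(X,p)$ of essential dimension
three. Then every regular point of $X$ has a neighborhood homeomorphic to an
open subset of $\RR^3$.
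\end{Thm}

\begin{Thm} \label{ThmB}
There are smooth metrics on $S^5$ with $\Ric\ge -1$ which converge to a
compact space $X$ of essential dimension four such that
$$
H_3(U,\ZZ)\to H_3(X,\ZZ)
$$
is nonzero for every nonempty open set $U\subset X$. In particular, no
nonempty open subset of $X$ is a manifold.
\end{Thm}

The cases of the question fit together as follows.

\begin{center}
\begin{tabular}{|l|c|l|}
\hline
dimensions & answer & source\\
\hline
$k=n$ & yes & [ChCo2]\\
$k\le 2$ & yes & [Ho], [KiLa], [BrDe]\\
$n=4$, $k=3$ & yes & Theorem~\ref{ThmA}\\
$n\ge 5$, $k=4$ & no & Theorem~\ref{ThmB}\\
$n=k+2\ge 8$ & no & [Zh2]\\
\hline
\end{tabular}
\end{center}

\begin{Cor} \label{Cor1}
The question of Hupp, Naber and Wang has a positive answer for $n\le 4$. For
each $n\ge 5$ it has a negative answer, even for sequences of metrics on one
closed manifold.
\end{Cor}

The bound on homology cannot be dropped from Theorem~\ref{ThmA}; see the
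remark in Section 4. We make no claim about the singular points of $X$.

There are three further sections. Section 2 uses no curvature. It introduces
the {\em sliding loops property} [Defn~\ref{slide}] and shows that, in its
presence, the intersection form bounds the number of places at which small
loops can die [Prop~\ref{count}]. Section 3 derives this property from the
Ricci bound and shows that the collapse is regular wherever a small loop
survives [Prop~\ref{cover}]. Section 4 constructs the five-spheres
[Props~\ref{holes} and~\ref{close}].

The results of Sections 2 and 3 also have the following consequence.

\begin{Cor} \label{Cor2}
Let $M_i^4$ be complete oriented manifolds with $\Ric\ge-\epsilon_i$, where
$\epsilon_i\to0$, and with $b_2(M_i)\le b$. Suppose $(M_i,p_i)\to(\RR^3,0)$.
After passing to a subsequence, there are smooth maps $u_i:B(p_i,2)\to\RR^3$
converging to the identity, and a set $D\subset\RR^3$ of at most $3b+2$
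points, with the following property. Over each connected open set
$\Omega\Subset B(0,1)\setminus D$, the map $u_i$ is a smooth circle bundle
for all large $i$.
\end{Cor}

Anderson's examples show that a lower Ricci bound gives no fibration theorem
without exceptional points [An]. For Einstein four-manifolds, Cheeger and
Tian confine the degeneration to finitely many points by means of the $L^2$
norm of the curvature [ChTi]. That norm is not controlled here, and the
intersection form takes its place.

\section{Topology and the Intersection Form}

In this section $M$ is a complete Riemannian four-manifold. Coefficients are
real unless indicated. When $M$ is oriented, $q(M)$ denotes the rank of the
intersection form on $H_2(M)$.

An {\em $\eta$-approximation} is a map which changes distances by at most
$\eta$ and has $\eta$-dense image. We say that $M$ is {\em $\delta$-flat} at
$(x,r)$ if there is a $\delta r$-approximation from $B(x,r/\delta)$ to the
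ball of the same radius in $\RR^3$ which sends $x$ to $0$. Note that the model
has dimension three.

\begin{Def} \label{slide} {\em
Fix $\Lambda\ge20$. A point $y$ has the {\em sliding loops property} at scale
$s$ if each class in $H^1(B(y,\Lambda s))$ which is nonzero on $B(y,10s)$ is
nonzero on $B(y',s)$ for every $y'\in B(y,10s)$.}
\end{Def}

\begin{Def} \label{pinch} {\em
With the same $\Lambda$, a point $y$ is {\em pinched} at scale $s$ if the
restriction $H^1(B(y,\Lambda s))\to H^1(B(y,s))$ is zero.}
\end{Def}

The example to keep in mind is a circle action with short orbits and isolated
fixed points. Only the points near a fixed point are pinched.

\begin{Prop} \label{count}
Let $\Lambda\ge20$, $0<\theta\le 1/10$ and $c=\theta/(100\Lambda)$. There is
$\delta>0$ for which the following holds. Let $M^4$ be oriented, let
$p\in M$, and let $0<t_1<\dots<t_N$ satisfy $t_{j+1}\ge(1+10\theta)t_j$.
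Suppose that $M$ is $\delta$-flat at $(p,t)$ for all $t\in[t_1,t_N]$. Suppose
also that, for each $j$, every point of $B(p,2t_j)$ has the sliding loops
property at scale $ct_j$, and some point $y_j$ with $d(p,y_j)=t_j$ is pinched
at that scale. Then
$$
N\le 3q(M)+2 .
$$
\end{Prop}

\pf{Proof}
Write $A(a,b)=\{a<d(p,\cdot)<b\}$, $s_j=ct_j$ and
$$
S_j(\lambda)=A\big((1-\lambda\theta)t_j,(1+\lambda\theta)t_j\big).
$$
The shells $S_j(3)$ are disjoint. We will show, when $N=3$, that the
intersection form of
$$
R=A\big((1-3\theta)t_1,(1+3\theta)t_3\big)
$$
is nonzero. In general, consecutive disjoint triples then give
$\lfloor N/3\rfloor$ disjoint open sets with nonzero forms, so that
$q(M)\ge\lfloor N/3\rfloor$.

We first construct a map from $R$ to $S^2$. For each $t=2^{-l}t_3$ in
$[t_1,t_3]$, flatness gives an approximation $\Phi_t:B(p,100t)\to\RR^3$ with
$\Phi_t(p)=0$. Inner products are determined by distances. So, after composing
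these maps one after another with elements of $O(3)$, two consecutive ones
differ on the smaller ball by at most $\eta t$, where $\eta\to0$ with
$\delta$. Averaging their values with a fine partition of unity gives a smooth
map $\Phi:R\to\RR^3\setminus\{0\}$. Only boundedly many scales contribute near
any point. Thus, for small $\delta$, on $S_j(3)$ the map $\Phi$ changes
distances by less than $s_j/10$, satisfies
$\big||\Phi|-d(p,\cdot)\big|<s_j/10$, and has $s_j/10$-dense image in the
corresponding Euclidean shell. Put $F=\Phi/|\Phi|$, and let $\omega$ be the
area form of $S^2$.

\step{Step 1: local classes vanish along each shell}
Fix $j$ and write $s=s_j$. For $y\in S_j(2)$ the ball $B(y,\Lambda s)$ lies in
$S_j(3)$. Suppose we are given classes $\xi_y\in H^1(B(y,\Lambda s))$, for
$y\in S_j(2)$, which agree on the intersections of these balls. We claim that
\begin{equation} \label{vanish}
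\xi_y=0 \mbox{ on } B(y,10s) \quad\mbox{for every } y\in S_j(2).
\end{equation}
If this fails at $y$, the sliding loops property shows that $\xi_{y'}$ is
nonzero on $B(y',s)$ for each $y'\in S_j(2)\cap B(y,10s)$. In particular
(\ref{vanish}) fails at $y'$. The Euclidean shell is connected, so $y$ is
joined to $y_j$ by a finite chain in $S_j(2)$ with steps shorter than $10s$.
Hence $\xi_{y_j}$ is nonzero on $B(y_j,s)$. This is impossible because $y_j$
is pinched.

\step{Step 2: the map $H^1(S_j(3))\to H^1(S_j(1))$ is zero}
Let $\xi\in H^1(S_j(3))$ and let $C$ be a loop in $S_j(1)$. The loop
$\Phi\circ C$ contracts in the Euclidean shell
$\big||x|-t_j\big|<3\theta t_j/2$. Triangulate a contracting disc so finely
that the images of the triangles, and the resulting arcs of $C$, have diameter
less than $s$. To each interior vertex assign a point of $S_j(2)$ whose image
under $\Phi$ is within $s/10$ of it. To each boundary vertex assign its point
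on $C$. Use the arcs of $C$ for boundary edges and minimal geodesics for the
other edges. This writes $C$ as a sum of loops, each lying in a ball
$B(y,10s)$ with $y\in S_j(2)$. By (\ref{vanish}), applied to the restrictions
of $\xi$, we have $\xi(C)=0$.

\step{Step 3: the form $F^*\omega$ is not exact on $S_2(3)$}
Suppose $F^*\omega=d\alpha$ there, and write $s=s_2$. For $y\in S_2(2)$, the
set $F(B(y,\Lambda s))$ lies in the open hemisphere centered at $F(y)$. Choose
a primitive $\lambda_y$ of $\omega$ on that hemisphere and let
$$
\xi_y=[\alpha-F^*\lambda_y]\in H^1(B(y,\Lambda s)).
$$
The intersection of two open hemispheres is convex, so these classes agree on
overlaps. Thus (\ref{vanish}) holds.

Triangulate the Euclidean sphere of radius $t_2$ by coherently oriented
triangles $T$ of diameter less than $s$. Transfer the vertices and edges to
$M$ as in Step 2. Each $T$ gives a loop $C_T$ in some $B(y,10s)$, and
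$\sum C_T=0$ as a chain. Fill $F\circ C_T$ by its geodesic cone $D_T$ with
vertex $F(y)$. By (\ref{vanish}),
$$
\int_{C_T}\alpha=\int_{F\circ C_T}\lambda_y=\int_{D_T}\omega .
$$
The left sides add up to zero. The discs $D_T$ fit together to a map from the
sphere to $S^2$ which is uniformly close to the radial projection, and so has
degree one. Hence the right sides add up to $4\pi$, a contradiction.

\step{Step 4: duality}
By Step 3 there is a two-cycle $z$ in $S_2(3)$ with $\int_zF^*\omega\neq0$.
Let $\zeta$ be a closed two-form with compact support in $S_2(3)$ which is
Poincar\'e dual to $z$. Suppose the intersection form of $R$ is zero. Then
$\zeta$ integrates to zero over every two-cycle in $R$, so $\zeta=d\beta$ on
$R$. The form $\beta$ is closed on $S_1(3)\cup S_3(3)$. By Step 2,
$\beta=d\phi$ on $S_1(1)\cup S_3(1)$.

Choose a function $\chi$ with compact support in $R$, equal to $1$ on
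$S_2(3)$, whose differential is supported in $S_1(1)\cup S_3(1)$. Then
$$
d(\chi\beta+\phi\,d\chi)=\zeta+d\chi\wedge(\beta-d\phi)=\zeta .
$$
So $\zeta$ has a primitive with compact support in $R$. Since $F^*\omega$ is
closed on all of $R$, Stokes' theorem gives
$\int_zF^*\omega=\int_R\zeta\wedge F^*\omega=0$. This contradicts the choice
of $z$.
\qed

\section{Ricci Curvature and Dimension Four}

The next proposition supplies the sliding loops property and describes the
points which are not pinched.

\begin{Prop} \label{cover}
For each $\epsilon>0$ there are $\Lambda\ge20$ and $v>0$ with the following
property. Let $M^4$ be complete with $\Ric\ge-\Lambda^{-1}s^{-2}$, and
$\Lambda^{-1}$-flat at $(y,s)$.
\begin{enumerate}
\item[(i)] The point $y$ has the sliding loops property at scale $s$.
\item[(ii)] Suppose $y$ is not pinched at scale $s$. If $\rho\le s$ and
$\vol B(y,\rho)<v\rho^4$, then $B(y,\rho)$ is within pointed Gromov-Hausdorff
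distance $\epsilon\rho$ of the ball of radius $\rho$ in $\RR^3$.
\item[(iii)] Suppose $y$ is not pinched at scale $s$. Let
$u:B(y,\Lambda s)\to\RR^3$ be a harmonic map with $u(y)=0$ which changes
distances by at most $s/\Lambda$. Then $du_y$ has rank three, and
$u^{-1}(0)\cap B(y,s/10)$ lies in one component of $u^{-1}(0)$.
\end{enumerate}
\end{Prop}

Propositions~\ref{count} and~\ref{cover} together give Theorem~\ref{ThmA} and
Corollary~\ref{Cor2}. The corollaries are proven at the end of Section 4.

We use the following known facts. They concern a convergent sequence
$(N_i^4,y_i)\to(Y,y)$, where the closed balls $\bar B(y_i,R_i)$ are compact
with $R_i\to\infty$, and the lower Ricci bounds tend to zero.

\begin{enumerate}
\item[(a)] If $Y$ contains a line, it splits off that line isometrically. On
any fixed ball, the coordinate of a Euclidean factor is a uniform limit of
harmonic functions on $N_i$ [ChCo1].
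\item[(b)] The Hausdorff dimension of $Y$ is at most four. It is at most three
if $\vol B(y_i,1)\to0$ [ChCo2].
\item[(c)] Suppose $Y=\RR^4$, and let $u_i:B(y_i,10)\to\RR^l$ be harmonic maps
with $u_i(y_i)=0$ which converge uniformly to an orthogonal projection. For
any $\rho_i\to0$, the spaces $(N_i,\rho_i^{-1}d,y_i)$ converge to $\RR^4$, and
there are matrices $T_i$ such that on these spaces a subsequence of $T_iu_i$
converges locally uniformly to an orthogonal projection onto $\RR^l$. If
$l=4$, then for large $i$ the map $u_i$ is a diffeomorphism from $B(y_i,1)$
onto a set containing $B(0,1/2)$.
\end{enumerate}

\noindent
Fact (c) is the sequential form of the transformation theorem and the
canonical Reifenberg theorem of Cheeger, Jiang and Naber [ChJiNa, Section 7].
Their hypotheses hold at all small scales by volume convergence [Co] and the
Bishop-Gromov inequality. We handle limits of covers as in [FuYa] and [KaWi].
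Applying (c) on a local cover in order to obtain a fibration is an idea of
Huang [Hu], who assumes that the local covers are noncollapsed.

\pf{Proof of Proposition~\ref{cover}}
Rescale so that $s=1$, and suppose there is a counterexample $(M_i,y_i)$ with
$\Lambda=i$ and $v=1/i$ for each $i$. Whichever assertion fails, we have a
class $\xi_i\in H^1(B(y_i,i))$ which is nonzero on $B(y_i,10)$. In case (i),
take the class which does not slide.

Let $(N_i,\hat y_i)$ be the cover of $B(y_i,i)$ belonging to the kernel of
$\xi_i:\pi_1\to\RR$. Its deck group $\Gamma_i$ is a subgroup of $\RR$, and so
is torsion free. Every loop in $B(y_i,10)$ based at $y_i$ is homotopic to a
product of loops of length at most $21$. Hence some
$\gamma_i\in\Gamma_i$ of infinite order moves $\hat y_i$ by at most $21$.

Pass to an equivariant limit $(N_i,\hat y_i,\Gamma_i)\to(Y,\hat y,G)$. Then
$Y/G=\RR^3$. Lines in the quotient lift to lines, so (a) gives
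$Y=\RR^3\times Z$, where $G$ acts trivially on $\RR^3$ and transitively on
$Z$. The points $\gamma_i^l\hat y_i$ leave every compact set in steps of
length at most $21$. Therefore $Z$ is unbounded. Being homogeneous, it
contains a line. By (a) and (b), $Z=\RR$. Thus
\begin{equation} \label{R4}
Y=\RR^3\times\RR, \quad\mbox{and the orbits of $G$ are the lines }
\{x\}\times\RR .
\end{equation}

For (i), let $y_i'\in B(y_i,10)$, and lift it to a point within distance $10$
of $\hat y_i$. By (\ref{R4}), for large $i$ some nontrivial element of
$\Gamma_i$ moves the lift by less than $1$. A minimal geodesic between the two
points projects to a loop in $B(y_i',1)$ on which $\xi_i$ is nonzero. So (i)
cannot fail.

Suppose (ii) fails at radii $\rho_i$. Since $M_i\to\RR^3$, we must have
$\rho_i\to0$. By (a) there are harmonic maps $u_i:B(y_i,10)\to\RR^3$ with
$u_i(y_i)=0$ converging to the identity. Their lifts $\hat u_i$ converge to
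the projection in (\ref{R4}). Now rescale by $\rho_i^{-1}$. By (c), along a
subsequence the covers converge to $\RR^4$ with some limit group $G'$, and the
$\Gamma_i$-invariant maps $T_i\hat u_i$ converge to an orthogonal projection
onto $\RR^3$. This projection is $G'$-invariant. So the rescaled $M_i$
converge to $\RR^3\times(\RR/G')$. Their unit balls have volume less than
$1/i$, so by (b) the factor $\RR/G'$ is a point. This contradicts the choice
of $\rho_i$.

For (iii), the given maps $u_i$ converge, along a subsequence, to an isometry
of $\RR^3$. Lift them and adjoin a harmonic function vanishing at $\hat y_i$
which converges to the fourth coordinate in (\ref{R4}). By (c) we obtain a
diffeomorphism from $B(\hat y_i,1)$ onto a set containing $B(0,1/2)$. So
$du_i$ has rank three at $y_i$. A point of $u_i^{-1}(0)\cap B(y_i,1/10)$ has a
lift with coordinates $(0,t)$, where $|t|<1/5$. The segment from $(0,0)$ to
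$(0,t)$ gives a path in $u_i^{-1}(0)$ joining that point to $y_i$.
\qed

\pf{Proof of Theorem~\ref{ThmA}}
Since the essential dimension is less than four, balls of fixed radius about
$p_i$ have volume tending to zero [ChCo2].

Suppose first that the $M_i$ are oriented. If $q(M_i)\ge l$, intersection with
$l$ suitable integral classes maps $H_2(M_i,\ZZ)$ onto a lattice of rank $l$.
By the Universal Coefficient Theorem, $\dim H_2(M_i,\ZZ_2)\ge l$. So
$q(M_i)\le b$ for some fixed $b$.

Let $x$ be regular, let $x_i\to x$, and fix $\epsilon>0$. Take $\Lambda$ and
$v$ from Proposition~\ref{cover}, and then $c$ and $\delta$ from
Proposition~\ref{count} with $\theta=1/10$. Because all tangent cones at $x$
are $\RR^3$, there is $r_0>0$ with the following property. Given $r>0$, for
all large $i$ and all $t\in[r,2r_0]$, the manifold $M_i$ is $\delta$-flat at
$(x_i,t)$, and Proposition~\ref{cover} applies with $s=ct$ at every point of
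$B(x_i,2t)$.

Fix a nonprincipal ultrafilter on the indices. For each
$y\in B(x,r_0)\setminus\{x\}$ choose $y_i\to y$. Call $y$ {\em bad} if the set
of $i$ for which $y_i$ is pinched at scale $c\,d(x_i,y_i)$ belongs to the
ultrafilter. If bad points accumulated at $x$, we could choose $3b+3$ of them
whose distances from $x$ increase by factors of at least three. For some large
$i$ all the corresponding points of $M_i$ would be pinched, contrary to
Proposition~\ref{count}. So some punctured ball $B(x,r_1)\setminus\{x\}$ has
no bad points.

Let $y\in B(x,r_1)$ and $\rho\le r_1$. If $\rho<c\,d(x,y)$, then
Proposition~\ref{cover}(ii) applies to $B(y_i,\rho)$ for infinitely many $i$.
Hence
\begin{equation} \label{reif}
d_{GH}\big(B(y,\rho),B_{\RR^3}(0,\rho)\big)\le\epsilon\rho .
\end{equation}
If $\rho\ge c\,d(x,y)$, then $B(y,\rho)\subset B(x,(1+c^{-1})\rho)$, and
(\ref{reif}) follows from the regularity of $x$ once $r_1$ is small. Thus
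(\ref{reif}) holds for all $y\in B(x,r_1)$ and all $\rho\le r_1$. For small
$\epsilon$, this is the hypothesis of the intrinsic Reifenberg theorem [ChCo2,
Thm A.1.1], which gives a neighborhood of $x$ homeomorphic to an open subset
of $\RR^3$.

Now suppose the $M_i$ are not orientable, and let $\hat M_i$ be their oriented
double covers. The transfer sequence gives
$\dim H_2(\hat M_i,\ZZ_2)\le2\dim H_2(M_i,\ZZ_2)$. A subsequence of
$\hat M_i$ converges to a space $\hat X$ with an isometry $\iota$ such that
$\iota^2=1$ and $X=\hat X/\iota$. Let $\hat x$ lie over $x$. If $\iota$ moves
$\hat x$, the projection is an isometry near $\hat x$, and the oriented
argument applies.

If $\iota$ fixes $\hat x$, each tangent cone at $\hat x$ has quotient $\RR^3$.
As before it is $\RR^3\times Z$, with $Z$ a single orbit. Since $Z$ is
connected, it is a point. So every tangent cone at $\hat x$ is $\RR^3$, with
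trivial action, and the oriented argument proves (\ref{reif}) near $\hat x$.
Put
$$
E(y,\rho)=\rho^{-1}\sup_{z\in B(y,\rho)}d(z,\iota z).
$$
For some small $\rho_0$ we have $E(y,\rho_0)\le1/10$ for all
$y\in B(\hat x,\rho_0)$. An isometric involution of $\RR^3$ which moves no
point of the unit ball by more than $1/10$ is trivial. So, by compactness and
(\ref{reif}) with $\epsilon$ small, $E(y,\rho)\le1/10$ implies
$E(y,\rho)\le1/20$, and hence $E(y,\rho/2)\le1/10$. Iterating gives
$\iota y=y$. The projection is again an isometry near $\hat x$, and the
theorem follows.
\qed

\section{Ricci Curvature and Dimension Five}

We collapse circles over a four dimensional disc with more and more holes. As
in [Zh1], the holes survive in the limit. Each hole adds homology to the total
space. We remove that homology by joining the hole to the boundary of the disc
with a tunnel which is too thin to appear in the limit.

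\begin{Def} {\em
A {\em base} $(Y,h,f)$ is a compact Riemannian four-manifold with boundary,
together with a function $f$ which is positive inside and zero on
$\partial Y$. On each boundary component $E$ we require that $|\nabla f|$ be a
constant $\kappa_E>0$, and that
$$
g=h+f^2d\vartheta^2
$$
extend smoothly over $E$ when $\vartheta$ has period $2\pi/\kappa_E$. The base
is {\em admissible} if $\Ric_g>-g$ everywhere, including over $\partial Y$.}
\end{Def}

The Ricci tensor of $g$ has no mixed terms. Its part along $Y$ and its
eigenvalue along the circle are
\begin{equation} \label{warp}
\Ric_h-\frac{\Hess f}{f}\qquad\mbox{and}\qquad-\frac{\Delta f}{f}.
\end{equation}
They do not change when $f$ is multiplied by a constant. The round $S^5$ gives
an admissible base $Y_0$, a hemisphere with its height function.

\begin{Prop} \label{holes}
Let $(Y,h,f)$ be admissible, let $S$ be a finite set of interior points, and
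let $\eta>0$. There is an admissible base $(Y',h',f')$, where $Y'$ is obtained
by removing an open ball of diameter less than $\eta$ around each point of
$S$. Moreover $(h',f')=(h,f)$ near $\partial Y$, and the inclusion $Y'\to Y$
is a $(1+\eta)$-Lipschitz $\eta$-approximation.
\end{Prop}

\begin{Prop} \label{close}
Let $(Y,h,f)$ be admissible, where $Y$ is a disc with finitely many interior
balls removed. For each $\eta>0$ there is a smooth metric on $S^5$ with
$\Ric\ge-1$ whose volume and whose Gromov-Hausdorff distance from $(Y,h)$ are
less than $\eta$.
\end{Prop}

\begin{Prop} \label{fill}
There is $v_0>0$ with the following property. Let $k_\lambda$,
$0\le\lambda\le1$, be a smooth path of metrics on $S^2\times S^2$ with
$\Ric>3$, where $k_0$ is a product of two round spheres of equal radius.
Suppose $\vol k_\lambda\ge\vol k_1$ for all $\lambda$, and $\vol k_1<v_0$.
Then an arbitrarily small neighborhood of the tip of the cone $dr^2+r^2k_1$
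can be replaced by a copy of $D^3\times S^2$ of arbitrarily small diameter, so
that the result is smooth with $\Ric\ge0$. The disc fills the first factor.
\end{Prop}

Propositions~\ref{holes} and~\ref{close} give Theorem~\ref{ThmB}.
Proposition~\ref{fill} is used at the ends of the tunnels.

\pf{Proof of Proposition~\ref{holes}}
We insert Riemannian Schwarzschild metrics, as Anderson did in [An], and
absorb the errors with a conformal factor. The same calculation will be needed
for tunnels. So we let $S$ be either a finite set, with $m=3$, or a disjoint
union of arcs, with $m=2$. The estimates are made over a compact part of $S$
in the interior of $Y$.

Let $\sigma$ be the distance from $S$ in the metric $\bar h=f^{-2}h$. Fix
$A\ge0$ and then a small $\sigma_0>0$. Let $\chi(\sigma)$ be a cutoff equal to
$1$ for $\sigma\le\sigma_0$ and to $0$ for $\sigma\ge2\sigma_0$. For small
$\mu>0$ put
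$$
W=1-\mu\chi\sigma^{-2}\quad(m=3),\qquad
W=1-\mu\chi(\sigma^{-1}+A\sigma)\quad(m=2).
$$
This function has one zero $\sigma_\mu$, which tends to $0$ with $\mu$. On
$[\sigma_\mu,\sigma_0]$ we have $W'>0$ and $(\sigma W)'\ge1/2$. Over
$Y'=\{\sigma\ge\sigma_\mu\}$ define
\begin{equation} \label{gmu}
g_\mu=f^2\big(\bar h+(W^{-1}-1)\,d\sigma^2+W\,d\vartheta^2\big).
\end{equation}
Away from $S$, it converges smoothly to $g$ as $\mu\to0$.

In Fermi coordinates $(z,y)\in\RR^{3-m}\times\RR^{m+1}$ we have $\sigma=|y|$
and $\bar h=dz^2+dy^2+Q$, where $Q$ is smooth and vanishes at $y=0$. Thus
$g_\mu=f^2(\gamma+Q)$, where
$$
\gamma=dz^2+W^{-1}d\sigma^2+\sigma^2g_{S^m}+W\,d\vartheta^2 .
$$
When $\vartheta$ has period $4\pi/W'(\sigma_\mu)$, the metric $\gamma$ closes
up smoothly at $\sigma=\sigma_\mu$, and $z$ and $y$ are smooth functions
there. So $g_\mu$ closes up smoothly as well.

Below, $C$ denotes constants independent of $\mu$, and $\sigma\le\sigma_0$.
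Near a point where $\sigma=t$, the metric $t^{-2}\gamma$ has the same form as
$\gamma$, with $W(t\,\cdot)$ in place of $W$. These functions form a smoothly
precompact family near $1$, with uniformly simple zeros. It follows that, with
respect to $\gamma$,
$$
|{\rm Rm}|\le C\sigma^{-2},\quad
|\nabla^lQ|\le C\sigma^{1-l}\ \ (l\le2),\quad
|\nabla^l\log f|\le C\sigma^{1-l}\ \ (l=1,2).
$$
For $m=3$, $\gamma$ is Ricci flat. For $m=2$, its nonzero Ricci eigenvalues
are $\mu A/\sigma$ and $2\mu A/\sigma$, which are bounded since
$\mu\le\sigma$. Hence
\begin{equation} \label{error}
|\Ric(g_\mu)|\le C\sigma^{-1}.
\end{equation}

Write $L\psi=3\Hess\psi+(\Delta\psi)g$ for any five dimensional metric $g$.
Then
$$
\Ric(e^{-2a\psi}g)=\Ric(g)+aL\psi+3a^2(d\psi\otimes d\psi-|d\psi|^2g).
$$
For $\gamma$ we have $|d\sigma|^2=W$. The eigenvalues of $\Hess\sigma$ are
$W'/2$ in the $\sigma$ and $\vartheta$ directions, $W/\sigma$ along $S^m$, and
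$0$ along $z$. Therefore
$$
L\sigma^{3/4}\ \ge\ \tfrac34\sigma^{-5/4}\big(\sigma W'+(m-1)W\big)\gamma
\ \ge\ \tfrac38\sigma^{-5/4}\gamma .
$$
Replacing $\gamma$ by $g_\mu$ changes the left side by $O(\sigma^{-1/4})$.

Let $\zeta$ be a function with values in $[0,1]$ such that
$|d\zeta|^2\le C\zeta$ and $|\Hess\zeta|\le C$ with respect to $g_\mu$. For
the present proposition $\zeta=1$. Define
\begin{equation} \label{gprime}
g'=\exp(-2a\zeta\chi\sigma^{3/4})\,g_\mu=h'+f'^2d\vartheta^2,\qquad 0<a\le1.
\end{equation}
The cross terms in $L(\zeta\sigma^{3/4})$ are of size
$|d\zeta|\sigma^{-1/4}$, which is at most an arbitrarily small multiple of
$\zeta\sigma^{-5/4}$ plus a constant. The terms quadratic in $a$ are at most
$Ca^2(\zeta^2\sigma^{-1/2}+1)$. So there is $\sigma_1>0$ such that
\begin{equation} \label{gain}
\Ric(g')\ge\Ric(g_\mu)+a\big(C^{-1}\zeta\sigma^{-5/4}-C\big)g_\mu
\qquad\mbox{for }\sigma\le\sigma_1,
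\end{equation}
with $\sigma_1$ and $C$ independent of $a$ and $\mu$.

We now choose the constants. The inequality $\Ric_g>-g$ holds with a positive
margin. First choose $a$ so small that the term $aC$ in (\ref{gain}), the
conformal factor itself, and its effect on the curvature where
$\sigma\ge\sigma_1$ use up less than half of this margin. Next choose
$\sigma_2<\sigma_1$ so that $aC^{-1}\sigma^{-5/4}$ exceeds the bound
(\ref{error}) for $\sigma\le\sigma_2$. Finally choose $\mu$ so small that
$g_\mu$ is sufficiently $C^2$-close to $g$ where $\sigma\ge\sigma_2$. Then
$\Ric(g')>-g'$.

It remains to compare distances. We have $h'\ge e^{-Ca}h$, which gives the
Lipschitz bound. For small $\sigma_3$, each point of $Y'$ with
$\sigma\le\sigma_3$ is joined radially to $\{\sigma=\sigma_3\}$ by a path of
length at most $C\sigma_3$. Since $S$ has codimension at least three, any two
points of the compact set $\{\sigma\ge\sigma_3\}$ are joined by an almost
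minimizing path in a fixed compact subset of $Y\setminus S$. On that subset
$h'$ is as close to $h$ as we like. So the inclusion is an
$\eta$-approximation if $a$, and then $\mu$, are small.
\qed

\pf{Proof of Proposition~\ref{close}}
For each hole choose a point on its boundary and a point on the outer boundary
of the disc, all of these points being distinct.

\step{Step 1: conical points}
Near a chosen point $p\in E$, give $\vartheta$ the period $2\pi/\kappa$, where
$\kappa=\kappa_E$. Then $g$ is smooth and $O(2)$-invariant. In normal
coordinates $g=g_0+O(r^2)$, with $g_0$ flat. We use a logarithmic cutoff
(cf.\ [Wr]). Given $\tau>0$, choose $\psi(r)\in[0,1]$, equal to $0$ near $p$
and to $1$ outside an arbitrarily small ball, with
$|r\psi'|+|r^2\psi''|\le\tau$. On that ball the metric $\psi g+(1-\psi)g_0$
has Ricci tensor $\psi\Ric_g(p)+O(\tau)+O(r)$. So we may make $g$ flat near
$p$ and keep $\Ric>-1$.

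In the flat ball, multiply the radii of the concentric spheres by a function
which is $C^2$-close to $1$ and equals a constant $\ell<1$ near $p$. Both
changes preserve the $O(2)$ symmetry, and hence the form
$h+f^2d\vartheta^2$. They change distances as little as we wish. Near $p$ we
now have $g=dr^2+\ell^2r^2k_P$, where
$$
k_P=\frac{\rho}{P}\,d\rho^2+\rho^2g_{S^2}+\frac{P}{\rho}\,\kappa^2d\vartheta^2
$$
and $P(\rho)=\rho-\rho^3$ for $0\le\rho\le1$. The boundary $E$ is $\rho=1$.
For any function $P$, the Ricci eigenvalues of $k_P$ are
\begin{equation} \label{RicP}
-\frac{P''}{2\rho}\qquad\mbox{and}\qquad\frac{1-P'}{\rho^2},
\end{equation}
each with multiplicity two.

\step{Step 2: tunnels}
Join each chosen pair of points by an embedded arc in the interior which
follows the ray $\rho=0$ near both ends. Take the arcs disjoint, and let $S$
be their union. In a conical neighborhood $f=\ell\kappa r\sqrt{1-\rho^2}$, so
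near $S$ the function $\sigma$ is given by $\rho=\tanh\kappa\sigma$. In
particular $S$ has a tubular neighborhood of uniform width for $\bar h$.

Form $g_\mu$ by (\ref{gmu}), with $m=2$ and $A=2\max_E\kappa_E^2$. Near each
conical point it is still the cone over $\ell^2k_P$, but now
$$
P=\rho-\rho^3-\mu\chi\Psi,\qquad
\Psi=\rho(1-\rho^2)(\sigma^{-1}+A\sigma),
$$
and $\rho$ ranges over $I=[\tanh\kappa\sigma_\mu,1]$. The function $\Psi$ is
smooth and even near $\rho=0$, with
$$
\Psi=\kappa\big(1+(A\kappa^{-2}-\tfrac43)\rho^2+O(\rho^4)\big).
$$
So $\Psi'\ge0$ and $\Psi''\ge0$ for $\sigma\le\sigma_0$, if $\sigma_0$ is
small. By (\ref{RicP}), $\Ric(k_P)\ge3$ there. Elsewhere the eigenvalues tend
uniformly to $3$ as $\mu\to0$. Since $\ell<1$, the cross section $\ell^2k_P$
has $\Ric>3$ for small $\mu$, and the cone has $\Ric\ge0$.

Choose $\zeta$ to be the square of a smooth function, equal to $1$ except well
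inside the conical neighborhoods. There let it be a function of $r$ which
vanishes near $r=0$. Define $g'$ by (\ref{gprime}). Where $\zeta=1$, the
argument for Proposition~\ref{holes} gives $\Ric(g')>-g'$. Where $\zeta<1$,
the same argument applies with $\Ric(g_\mu)\ge0$ in place of (\ref{error}).
The distance estimate also carries over, since a point near a tip can first be
moved a short way outward along its ray.

We have obtained a space $Y'$, as close to $Y$ as we wish, which is an
admissible base away from finitely many tips. Near each tip $g'$ is the cone
over $\ell^2k_P$. We rename its data $(h,f)$, and let $E$ denote a component
of its boundary with the tips removed.

\step{Step 3: shrinking the circles}
Given $\tau,s_0>0$ and $0<\beta<1$, there is a smooth function $\phi$ on
$[0,\infty)$, positive for $s>0$, such that
\begin{equation} \label{phi}
\phi=s\mbox{ near }0,\quad \phi=\beta s\mbox{ for }s\ge s_0,\quad
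|\phi-s\phi'|\le\tau\phi,\quad \phi''\le\tau\phi,
\end{equation}
and $\phi\le2\beta s_0$ on $[0,s_0]$. To construct it, assume $\tau<1-\beta$.
Take $s$ on $[0,1]$, then $s^{1-\tau/2}$ until the slope is $\beta$, and then
the tangent line $\beta s+b$. Smooth this concave function slightly to get
$\phi_0$. For small $t$, the function $t\phi_0(s/t)$ equals $\beta s+tb$ for
$s\ge s_0/2$. Cut off the constant $tb$ on $[s_0/2,s_0]$.

Choose a positive smooth function $w$ on $Y'$ minus the tips, equal to $r$
near each tip. Near $E$ let $s=f/(\kappa_Ew)$. Fix $s_0$ so that the collars
$\{s\le s_0\}$ are disjoint. This is possible because near a tip $s$ does not
depend on $r$. For small $\epsilon>0$ put $f_\epsilon=w\phi(s)$ on the collar
of $E$, with $\beta=\epsilon\kappa_E$, and $f_\epsilon=\epsilon f$ elsewhere.
Then $f_\epsilon\le C\epsilon w$. Near $E$ we have $f_\epsilon=f/\kappa_E$, so
$$
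g_\epsilon=h+f_\epsilon^2d\vartheta^2,\qquad\vartheta\in\RR/2\pi\ZZ,
$$
is smooth away from the tips. On a collar,
$$
\frac{\Hess f_\epsilon}{f_\epsilon}-\frac{\Hess f}{f}
=\Big(1-\frac{s\phi'}{\phi}\Big)\Big(\frac{\Hess w}{w}-\frac{\Hess f}{f}\Big)
+\frac{\phi''}{\phi}\,ds\otimes ds .
$$
The tensor $\Hess f/f$ is part of the curvature of $g'$, so it is bounded away
from the tips. By (\ref{warp}) and (\ref{phi}), the Ricci curvature there
drops by at most $C\tau$, with $C$ independent of $\epsilon$. Near a tip,
$g_\epsilon$ is the cone over the metric $k^\epsilon$ obtained from
$\ell^2k_P$ by the same operation with $w=1$. Fix $\tau$ small. Then, for all
small $\epsilon$, we have $\Ric(k^\epsilon)>3$ and
$\Ric(g_\epsilon)>-g_\epsilon$.

\step{Step 4: filling the tips}
The metric $k^\epsilon$ is a smooth metric on $\Sigma\times S^2$, where
$\Sigma$ is the two-sphere with coordinates $(\rho,\vartheta)$. Its volume
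tends to zero with $\epsilon$. We construct a path as in
Proposition~\ref{fill}.

For $0\le t\le1$ let $\alpha=(1-t)\rho+t$, and consider over $I$ the metrics
$$
\frac{\alpha}{P}\,d\rho^2+\alpha^2g_{S^2}
+\frac{P}{\alpha}\,\kappa^2d\vartheta^2 .
$$
Their Ricci eigenvalues are $-P''/(2\alpha)$ and $(1-(1-t)P')/\alpha^2$. These
are positive, because $P''<0$ and $P'<1$ by Step 2. Multiply the metrics by
$\ell^2$ and apply Step 3, with $w=1$, with one small $\epsilon_0$ and one
small $\tau$ for all $t$. This can be done smoothly in $t$. Indeed, the
conditions (\ref{phi}) are convex, so we may use convex combinations of the
function $s$ and the function $\phi$ belonging to the least $\beta$ that
occurs.

We get a path of smooth metrics of positive Ricci curvature. It starts at a
metric $k^*$ with $\Ric>3$. It ends at the product of a positively curved
metric on $\Sigma$ with a round sphere. Continue it to a product of equal
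round spheres by interpolating linearly the logarithm of the uniformizing
conformal factor on $\Sigma$, which keeps the Gauss curvature positive.
Rescale along the path, leaving $k^*$ fixed, so that $\Ric>3$ throughout. This
path is independent of $\epsilon$, so its volumes exceed $\vol k^\epsilon$
when $\epsilon$ is small.

The metrics $k^*$ and $k^\epsilon$ differ only in the function giving the
length of the circle, and the two functions agree near the ends of $I$.
Interpolate linearly between them. By (\ref{warp}), the condition $\Ric>3$ is
a linear inequality in this function, so it is preserved. The volume varies
linearly, so it stays at least $\vol k^\epsilon$. After reparametrizing the
combined path, Proposition~\ref{fill} replaces each tip by a small
$D^3\times S^2$, with $D^3$ filling $\Sigma$.

\step{Step 5: the resulting manifold}
We now have a smooth closed manifold with $\Ric\ge-1$. Outside the fillings it
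projects to $Y'$ with fibers of length $O(\epsilon)$. So its volume and its
distance from $Y$ can be made less than $\eta$.

Every diffeomorphism of $S^2$ extends over $D^3$. Thus, in determining the
diffeomorphism type, we may extend the rotation of $\Sigma$ linearly over each
filling. The quotient of a filling is the product of a half disc with $S^2$.
It is attached along $I\times S^2$, and it joins the wall of the tunnel to the
adjacent boundary component. The full quotient is therefore $Y$ with tubular
neighborhoods of the arcs removed. Each hole together with its tunnel is a
regular neighborhood of an arc with one end on $\partial D^4$, so this
quotient is again $D^4$. Our manifold is $D^4\times S^1$ with the circles over
the boundary collapsed, which is $S^5$.
\qed

\pf{Proof of Proposition~\ref{fill}}
We combine the slowly varying cones of Colding and Naber [CoNa2] with a doubly
warped cap of the kind used by Sha and Yang [ShYa].

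Shrink each $k_\lambda$ to the volume of $k_1$, which preserves $\Ric>3$. By
Moser's theorem, after an isotopy the metrics have the same volume form.
Choose $0<\nu<1$ so that $\Ric(k_\lambda)>3(1+\nu)^2$ for all $\lambda$.
Consider
$$
dr^2+F(r)^2k_{\lambda(r)},\qquad F(0)=0,\quad
F'=1+\nu\,\chi_1\Big(\frac{\log r}{T}\Big),\quad
\lambda=\chi_2\Big(\frac{\log r}{T}\Big).
$$
Here $\chi_1$ decreases from $1$ to $0$ on $[0,3]$, with $\chi_1'<0$ on
$[1,2]$, and $\chi_2$ increases from $0$ to $1$ on $[1,2]$. Both are constant
on either side of these intervals of change. Where $\lambda$ is constant, we
have a warped product with $F$ concave and $F'\le1+\nu$, so $\Ric\ge0$.

Where $\lambda$ varies, $|\lambda'|\le C/(Tr)$ and
$|\lambda''|\le C/(Tr^2)$. Since $\dot k=\partial k/\partial\lambda$ is trace
free, for large $T$ we have
$$
\Ric(\partial_r,\partial_r)=-\frac{4F''}{F}-\frac14\lambda'^2|\dot k|^2
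\ \ge\ \frac{1}{CTr^2}.
$$
The mixed terms are $O(1/(Tr^2))$. On unit tangential vectors the Ricci
curvature is at least
$$
\frac{\min\Ric(k_\lambda)-3F'^2}{F^2}-\frac{C}{Tr^2}\ \ge\ \frac1{Cr^2}.
$$
So $\Ric\ge0$ for large $T$. For large $r$ the metric is the exterior of the
cone over $k_1$. For $r\le1$ it is the cone over a product of two spheres of
equal radius $e$, and $e$ is small if $v_0$ is small.

To cap this cone, let $H\ge0$ be a nonzero smooth function supported in
$[1,2]$. Solve $a''=tHa$ and $b''=-tHb$, with $a(0)=b'(0)=1$ and
$a'(0)=b(0)=0$. At $t=0$ we have $a'/a<b'/b$ at $r=2$. At the first $t$ for
which $b'(2)=0$, the inequality is reversed. For some intermediate $t$ the two
ratios are equal and positive. After multiplying $a$ and $b$ by constants, we
then have $a=b=r+{\rm const}$ for $r\ge2$.

The metric $dr^2+e^2b^2g_{S^2}+e^2a^2g_{S^2}$ has zero radial Ricci curvature.
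For small $e$ its Ricci curvature along the spheres is positive. For $r\ge2$
it is the required cone. For $r\le1$ it is the product of a round sphere with
a three dimensional cone over a small round sphere, and the tip of that cone
can be rounded with nonnegative curvature. Scale this cap down and insert it
in the region $r<1$. Finally, scale down the whole construction.
\qed

\pf{Proof of Theorem~\ref{ThmB}}
Fix a small $\eta_0>0$ and let $\eta_j=2^{-j}\eta_0$. Starting from the
hemisphere $Y_0$, obtain $Y_j$ from $Y_{j-1}$ by Proposition~\ref{holes}, with
$\eta=\eta_j$ and with $S$ an $\eta_j$-dense set. The spaces $Y_j$ form a
Cauchy sequence. Let $X$ be their limit. By Proposition~\ref{close}, $X$ is
also a limit of five-spheres with $\Ric\ge-1$ and volume tending to zero. So
its essential dimension is at most four. Essential dimension is lower
semicontinuous under convergence of such spaces [Ki], and $X$ tends to $Y_0$
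as $\eta_0\to0$. Hence it is four when $\eta_0$ is small.

We detect the holes in $X$ by the method of [HuNaWa]. For $l>j$ the inclusion
$Y_l\to Y_j$ is $2$-Lipschitz and changes distances by at most $\eta_j$. Let
$E$ be a boundary sphere created at stage $j$. Its induced metric never
changes afterwards, so the inclusions $E\to Y_l$ are $1$-Lipschitz. By the
Arzel\`a-Ascoli theorem we obtain continuous maps
$$
E\stackrel{i_E}{\longrightarrow}X\stackrel{\pi_j}{\longrightarrow}Y_j
$$
whose composition is the inclusion, where $\pi_j$ changes distances by at most
$\eta_j$. Since $E$ is nonzero in $H_3(Y_j,\ZZ)$, the cycle $i_E$ is nonzero
in $H_3(X,\ZZ)$.

Every ball of radius $10\eta_j$ in $Y_j$ contains such a sphere $E$. So every
ball of radius $20\eta_j$ in $X$ contains some $i_E(E)$. Thus every nonempty
open set carries a nonzero class of $H_3(X,\ZZ)$, and no such set is
contractible.
\qed

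\bigskip

Note that the tunnels are the only part of the construction which needs five
dimensions, since an arc must have codimension at least three in the base. The
proof of Proposition~\ref{holes} works for points in a three dimensional base,
with $m=2$, $A=0$ and $L\psi=2\Hess\psi+(\Delta\psi)g$. Shrinking the circles
as in Step 3 then gives closed four-manifolds whose three dimensional limit is
nowhere a manifold. So Theorem~\ref{ThmA} is false without its bound on
homology.

\pf{Proof of Corollary~\ref{Cor1}}
Let $n\le4$. The cases $k=n$ and $k\le2$ are covered by the results quoted in
the introduction. In the remaining case $(n,k)=(4,3)$, a bound on the number
of generators of $H_*(M_i,\ZZ)$ bounds $\dim H_2(M_i,\ZZ_2)$. Regular points
are dense, so Theorem~\ref{ThmA} gives an open dense manifold subset.

For $n=5$ use Theorem~\ref{ThmB}. For $n>5$, take the products of those
five-spheres with round spheres $S^{n-5}$ whose radii tend to zero. The limit
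is the same space $X$.
\qed

\pf{Proof of Corollary~\ref{Cor2}}
By fact (a), choose harmonic maps $u_i:B(p_i,2)\to\RR^3$ converging uniformly
to the identity. For large $i$ they are proper over $B(0,1)$, and the
diameters of their fibers tend to zero. Let $Z_i$ be the set of points over
$B(0,1)$ which are critical or lie in a disconnected fiber. Along a
subsequence, the closures of $u_i(Z_i)$ converge to a compact set $D$,
possibly empty.

Suppose $D$ contains $3b+3$ distinct points, and approximate them by points
$y_{i,j}\in Z_i$. Choose $o\in B(0,1)$ whose distances $t_j$ from these points
are positive and distinct, and order them increasingly. Let $o_i\to o$. Choose
$\theta\le1/10$ with $t_{j+1}>(1+10\theta)t_j$. Take $\Lambda$ from
Proposition~\ref{cover} with $\epsilon=1$, and $c$ from
Proposition~\ref{count}. For large $i$ the flatness and curvature hypotheses
of both propositions hold at the scales concerned. By
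Proposition~\ref{cover}(iii), each $y_{i,j}$ is pinched at scale
$c\,d(o_i,y_{i,j})$. Since $q(M_i)\le b$, this contradicts
Proposition~\ref{count}.

So $D$ has at most $3b+2$ points. Over $\Omega$, for large $i$, the map $u_i$
is a proper submersion with connected fibers. Its image is nonempty, open and
closed in $\Omega$. By Ehresmann's theorem it is a circle bundle.
\qed

\end{document}
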